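\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Rr}{\mathbb R}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\Qq}{\mathbb Q}
\newcommand{\NN}{\mathcal N}
\newcommand{\s}{\mathbf{s}}
\renewcommand{\t}{\mathbf{t}}
\renewcommand{\gg}{\mathfrak{g}}
\newcommand{\ii}{\mathfrak{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\Lie}{\mathcal L}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Ker}{Ker}

\begin{document}

\title{Lie's third theorem for Poisson brackets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the compactly supported functions on an arbitrary Poisson
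manifold form the Lie algebra of a regular Lie group. The same holds for
Jacobi brackets and for the sections of any Lie algebroid, integrable or
not. This answers questions of Crainic--Fernandes and of
Schmeding--Wockel. The Weinstein groupoid of a Poisson manifold is a family
of homogeneous spaces of this group. We also sharpen the criterion for its
smoothness: it is enough that the groupoid be locally Hausdorff, and the
obstructions are always detected by the symplectic areas of spheres in the
regular leaves.
\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

A \textbf{Poisson manifold} is a manifold $M$ whose smooth functions carry a
Lie bracket $\{\cdot,\cdot\}$ that is a derivation in each entry. Crainic and
Fernandes begin \cite{CF04} with the most direct form of the problem of
integrating such a bracket:
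\begin{itemize}
\item Is the Poisson algebra of $M$ the Lie algebra of a Lie group?
\end{itemize}
They regard this question as out of reach, and turn to a finite dimensional
substitute. The bundle $T^*M$ is a Lie algebroid, with anchor
$\#df=\{f,\cdot\}$ and bracket $[df,dg]=d\{f,g\}$. Its paths, taken up to
homotopy, form a topological groupoid $\Sigma(M)$, the \textbf{Weinstein
groupoid}. At each point there is a \textbf{monodromy group}
$\NN_x\subset T_x^*M$, which comes from the second homotopy group of the
symplectic leaf. Their main theorem reads:

\begin{theorem}[Crainic--Fernandes \cite{CF04}]\label{thm:CF}
A Poisson manifold $M$ is integrable by a symplectic Lie groupoid if and only
if the algebroid $T^*M$ is integrable, if and only if $\Sigma(M)$ is a smooth
manifold, and if and only if the groups $\NN_x$, $x\in M$, are locally
uniformly discrete.
\end{theorem}

The last condition means that some neighborhood of the zero section of $T^*M$
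contains no non-zero element of $\NN=\bigcup_x\NN_x$. It already fails for
simple Poisson structures on $S^2\times S^1$.

We show that the original question has a positive answer with no condition on
the monodromy, and that the resulting Lie group determines $\Sigma(M)$ through
its action on $M$. We also show that the last two conditions of Theorem
\ref{thm:CF} can be replaced by much weaker ones.

To state the result, let $M_\reg$ be the dense open set where the rank of the
Poisson tensor is locally constant. A 2-sphere $\gamma$ in the leaf through
$y\in M_\reg$, based at $y$, can be deformed into the nearby leaves. The
derivative of its symplectic area is a conormal vector
$A'_\omega(\gamma)\in T^*_yM$. Fix a Riemannian metric and put
\[
r(y)=\inf\{|A'_\omega(\gamma)|: A'_\omega(\gamma)\ne0\}\in[0,+\infty].
\]

\begin{theorem}\label{thm:main}
Let $M$ be any Poisson manifold.
\begin{enumerate}
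\item[(a)] $(C_c^\infty(M),\{\cdot,\cdot\})$ is the Lie algebra of a simply
connected regular Lie group $G(M)$, which acts smoothly on $M$ by Hamiltonian
diffeomorphisms.
\item[(b)] $\Sigma(M)$ is the image of the action groupoid $G(M)\ltimes M$
under a continuous morphism. Its source fiber at $x$ is thereby identified
with the set $G(M)/K_x$, where $K_x$ is the subgroup obtained by integrating
the time-dependent Hamiltonians which are critical at $x$.
\item[(c)] The following are equivalent:
\begin{enumerate}
\item[(i)] $M$ is integrable by a symplectic Lie groupoid;
\item[(ii)] $\Sigma(M)$ is locally Hausdorff;
\item[(iii)] $K=\{(g,x):g\in K_x\}$ is locally closed in $G(M)\times M$;
\item[(iv)] for some (or any) dense subset $D\subset M_\reg$,
\[ \liminf_{y\to x,\ y\in D} r(y)>0\quad\text{for all }x\in M.\]
\end{enumerate}
\end{enumerate}
\end{theorem}

For compact $M$, part (a) says that the whole Poisson algebra $C^\infty(M)$
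integrates to a Fr\'echet Lie group, regular in the sense of Milnor
\cite{Mil}. For non-compact $M$ the restriction on supports cannot be dropped
(see Section \ref{ex:sharp}). Condition (iv) removes the need to compute the
monodromy of any singular leaf. In \cite{CF04}, symplectic areas give a
criterion only when $M$ is regular.

There is a parallel question for a Lie algebroid $A$. Schmeding and Wockel
\cite[Section 3]{SW1} note that, over a compact base, $\Gamma(A)$ integrates
to a Lie group whenever $A$ is integrable, and they ask about the converse:
\begin{itemize}
\item Do the obstructions to integrating $A$ also obstruct the integration of
its Lie algebra of sections?
\end{itemize}
They never do. Recall that a \textbf{Jacobi bracket}, or local Lie algebra of
rank one \cite{Kir}, is a Lie bracket on the sections of a real line bundle
which is a first order differential operator in each entry. Poisson brackets
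are a special case.

\begin{theorem}\label{thm:Lie3}
Each of the following is the Lie algebra of a simply connected regular Lie
group:
\begin{enumerate}
\item[(i)] $\Gamma_c(A)$, for any Lie algebroid $A$;
\item[(ii)] $\Gamma_c(E)$, for any line bundle $E$ with a Jacobi bracket;
\item[(iii)] the closed 1-forms with compact support on any Poisson manifold.
\end{enumerate}
\end{theorem}

Let us compare this with earlier work. For symplectic manifolds the problem is
classical; see for instance Banyaga and Donato \cite{BD}. When an integrating
Lie groupoid exists, one can use its group of bisections, or of Lagrangian or
Legendrian bisections. This is the approach of Dazord \cite{Daz}, Rybicki
\cite{Ryb1,Ryb2}, Schmeding and Wockel \cite{SW1}, and Smilde \cite{Smi}. For
the Poisson algebra itself it requires a contact groupoid, whose existence has
obstructions of its own \cite{CZ}. Without integrability, the known
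integrations are stacks \cite{TZ} or local objects \cite{CF03,CMS1,CMS2}. In
particular, Nair and Romeo \cite{NR} recently studied the local Lie group of
bisections of a local Lie groupoid, and globalized it under the assumption
that the local groupoid is globalizable. The passage from local to global is
the essential difficulty, since an infinite dimensional local Lie group need
not embed in any group \cite{vEK}.

Part (c) of Theorem \ref{thm:main} has two precursors. Condition (iii) is
modeled on \cite[Theorem E]{SW2}, which treats the algebroid of a closed
2-form and assumes that its Lie algebra of sections integrates. The case of
(iv) where the monodromy vanishes at the regular points goes back to Debord
\cite{Deb1} and to \cite[Corollary 5.9]{CF03}.

The idea behind Theorem \ref{thm:Lie3} is the following. The obstructions to
integrating $A$ come from all the 2-spheres in a leaf $L$. Those to
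integrating $\Gamma_c(A)$ come only from spheres which belong to a continuous
family with one sphere based at each point of $L$. For the algebroid of a
closed 2-form this was observed by Neeb \cite[Section IX]{Neeb}. An argument
of Gottlieb \cite{Got} shows that such spheres have finite order in
$\pi_2(L)$, and so they cannot produce small monodromy.

In Section \ref{paths} we define the candidate group. The vanishing of the
obstruction is proved in Section \ref{monodromy}, and the Lie group structure
is constructed in Section \ref{group}. Section \ref{smoothness} completes the
proof of Theorem \ref{thm:main}, and Section \ref{examples} gives examples.

\begin{remark}[Conventions]
The manifold $M$ is finite dimensional, Hausdorff, second countable and
without boundary. Lie groupoids may be non-Hausdorff. Infinite dimensional Lie
groups are those of Kriegl and Michor \cite{KM}: a map is smooth if it takes
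smooth curves to smooth curves, and manifolds carry the final topology with
respect to smooth curves. For Fr\'echet spaces this agrees with Milnor's
calculus. A smooth family in $\Gamma_c(A)$ is a family of sections which is
smooth in all variables and, locally in the parameters, has support in a fixed
compact set.

A Lie group with Lie algebra $\gg$ is \textbf{regular} if every smooth curve
$a$ in $\gg$ is the right logarithmic derivative of a smooth curve $g$ with
$g(0)=1$, and $g(1)$ depends smoothly on $a$. A simply connected regular Lie
group is determined by its Lie algebra \cite[40.3]{KM}. Brackets are defined
by right-invariant vector fields. Finally, ``$C^1$'' always refers to the fine
(Whitney) $C^1$-topology on $\Gamma_c(A)$, which is locally convex and coarser
than the usual topology.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Paths of sections and their homotopy}\label{paths}
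%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $p:A\to M$ be a Lie algebroid with anchor $\#$, and let $I=[0,1]$. An
\textbf{$A$-path} is a Lie algebroid morphism $a\,dt:TI\to A$. An
\textbf{$A$-homotopy} from $a(0,\cdot)$ to $a(1,\cdot)$ is a morphism
\[ a(\eps,t)\,dt+b(\eps,t)\,d\eps:TI^2\to A,
\qquad b(\eps,0)=b(\eps,1)=0.\]
For any morphism $TI^2\to A$, the component $b$ solves a linear ordinary
differential equation in $t$, so it is determined by $a$ and $b(\cdot,0)$. For
$A=T^*M$ the homotopy classes of $A$-paths form $\Sigma(M)$, which has the
quotient topology of the space of $A$-paths of class $C^1$. One obtains the
same classes from smooth paths and smooth homotopies, and we use these. See
\cite{CF03,CF04,CFM} for this material.

Now let $\gg$ be a closed Lie subalgebra of $\Gamma_c(A)$. A smooth
$\gg$-valued 1-form $a\,dt+b\,d\eps$ on $I^2$ is called \textbf{flat} if
\begin{equation}\label{eq:flat}
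\partial_tb-\partial_\eps a+[a,b]=0.
\end{equation}

\begin{definition}
A \textbf{$\gg$-path} is a smooth $\gg$-valued 1-form $a\,dt$ on $I$. A
\textbf{homotopy} from $a(0,\cdot)$ to $a(1,\cdot)$ is a flat $\gg$-valued
form on $I^2$ with $b(\eps,0)=b(\eps,1)=0$. We write $G(\gg)$ for the set of
homotopy classes of $\gg$-paths.
\end{definition}

For a finite dimensional Lie algebra, this is the construction of the simply
connected Lie group given by Duistermaat and Kolk \cite{DK}. Pull-backs of
flat forms, and of $\gg$-paths, by smooth maps defined on $I^2$ are flat.
Hence the usual arguments for the fundamental group apply. Reparametrization
preserves the class of a path, so we may assume that paths vanish near their
end points, and concatenation makes $G(\gg)$ a group. In $[a][a']$ the path
$a'$ comes first. For any flat form on $I^2$, deforming one half of the
boundary into the other gives
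\begin{equation}\label{eq:square}
[a(1,\cdot)]\,[b(\cdot,0)]=[b(\cdot,1)]\,[a(0,\cdot)].
\end{equation}

A $\gg$-path $a$ determines an $A$-path starting at each $x\in M$, namely
\[ a^x(t)=a(t)(\phi^t(x)),\]
where $\phi^t$ is the flow of the time-dependent vector field $\#a(t)$. This
flow is complete because the supports lie in a fixed compact set. The next
lemma is a version of \cite[Proposition 1.3]{CF03}.

\begin{lemma}\label{lem:eval}
Let $a\,dt+b\,d\eps$ be a flat $\Gamma_c(A)$-valued form with $b(\eps,0)=0$.
Let $t\mapsto F(\eps,t,x)$ be the integral curve of $\#a(\eps,\cdot)$ starting
at $x$. Then $\partial_\eps F=\#b\circ F$, and for each $x$ the values of $a$
and $b$ along $F(\cdot,\cdot,x)$ define a morphism $TI^2\to A$. In particular,
homotopic $\gg$-paths give homotopic $A$-paths at every point.
\end{lemma}

\begin{proof}
By \eqref{eq:flat}, the sections $X=\partial_t+a$ and $Y=\partial_\eps+b$ of
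the product algebroid $TI^2\times A$ commute. So do the vector fields $\#X$
and $\#Y$ on $I^2\times M$. The curve $\eps\mapsto(\eps,0,x)$ is an integral
curve of $\#Y$, hence so is its image $\eps\mapsto(\eps,t,F(\eps,t,x))$ under
the flow of $\#X$. This gives the formula for $\partial_\eps F$. Over the
graph of $F(\cdot,\cdot,x)$, the sections $X$ and $Y$ span a subalgebroid
isomorphic to $TI^2$. Its projection to $A$ is the required morphism.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Monodromy along families of spheres}\label{monodromy}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $L$ be the leaf of $A$ through $x$, let $\ii_x=\Ker\#_x$ be the isotropy
Lie algebra, and let $G(\ii_x)$ be its simply connected Lie group. We recall
from \cite[Section 3]{CF03} that there is a homomorphism with central image
\[ \partial:\pi_2(L,x)\to G(\ii_x) \]
with the following property. If an $A$-homotopy joins the zero path at $x$ to
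a path $a_1$ in $\ii_x$, and $\gamma:I^2/\partial I^2\to L$ is its base map,
then $\partial[\gamma]$ is the element represented by $a_1$. When $a_1$ is the
constant path $v$, this element is $\exp v$.

The monodromy group $\NN_x$ is the additive group of those $v$ in the center
of $\ii_x$ whose constant path is $A$-homotopic to zero. The identity
component of the center of a simply connected Lie group is a vector group.
Therefore
\begin{equation}\label{eq:inj}
\exp:\NN_x\to\partial(\pi_2(L,x))\quad\text{is an injective homomorphism.}
\end{equation}
In particular, $\NN_x$ is countable.

Choose a metric on the vector bundle $A$ and an ordinary linear connection
$\nabla$ preserving it. The \textbf{geodesic} $a_v$ with initial value
$v\in A$ is the $A$-path which starts at $v$ and is parallel along its base
path $\gamma_v$. By a \textbf{tube} we mean a set
$\{v\in A:|v|<\rho(p(v))\}$, where $\rho$ is a positive continuous function on
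$M$. The first estimate in the next proof is a period bound in the style of
Yorke \cite{Yor}. Such bounds were applied to holonomy groupoids by Debord
\cite{Deb2}.

\begin{lemma}\label{lem:short}
There is a tube $U$ with the following properties. For $v\in U\cap A_x$ the
geodesic $a_v$ is defined on $I$. It is $A$-homotopic to the zero path if and
only if $v\in\NN_x$, and in that case it is the constant path $v$.
\end{lemma}

\begin{proof}
By a partition of unity, it suffices to find a radius that works near a given
point of $M$. Choose coordinates and a trivialization of $A$ there. The
geodesic equations take the form
\[ \dot\gamma=\#_\gamma a,\qquad \dot a=-\Gamma_\gamma(\dot\gamma,a), \]
with $\Gamma$ bilinear. Since $|a_v(t)|=|v|$, for $x$ near the given point and
$v$ small the geodesic is defined on $I$ and stays over a fixed compact subset
of the chart. Differentiating the first equation, we find a constant $C$ with
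$|\ddot\gamma_v|\le C|v|\,|\dot\gamma_v|$. By Gronwall's inequality,
\[ |\dot\gamma_v(t)-\dot\gamma_v(0)|\le(e^{C|v|}-1)\,|\dot\gamma_v(0)|,
\qquad t\in I.\]
The bracket of $\ii_x$ is given by the structure functions of $A$. So we may
also assume that $\|\ad_v\|\le C|v|$ on $\ii_x$, for all $v\in\ii_x$. We
require that $C|v|<\log2$.

Suppose that $a_v$ is homotopic to zero. Then $\gamma_v$ is a loop, so
$\int_0^1\dot\gamma_v\,dt=0$, and the estimate forces $\dot\gamma_v(0)=0$.
Hence $v\in\ii_x$ and $a_v$ is constant. It follows that $\exp v$ lies in the
image of $\partial$, so it is central and $e^{\ad_v}=\mathrm{id}$. The number
$c=\|\ad_v\|<1$ then satisfies $c\le e^c-1-c$, which gives $c=0$. Thus $v$ is
central and $v\in\NN_x$. The converse is clear, since $a_v$ is constant for
every $v\in\ii_x$.
\end{proof}

The topological input is the following fact about evaluation subgroups, which
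goes back to Gottlieb \cite{Got}; see also F\'elix and Halperin \cite{FH}. We
include the proof, since our leaves need not be compact or of finite type.

\begin{lemma}\label{lem:Gottlieb}
Let $L$ be a connected finite dimensional manifold, and let
$F:S^2\times L\to L$ be continuous, with $F(*,y)=y$ for all $y$. Then for each
$x\in L$ the class of $F(\cdot,x)$ has finite order in $\pi_2(L,x)$.
\end{lemma}

\begin{proof}
After lifting $F$ to the universal cover, we may assume that $L$ is simply
connected, so that $\pi_2(L)=H_2(L;\Zz)$. If the class has infinite order,
some $u\in H^2(L;\Qq)$ takes the value $1$ on it. Then
$F^*u=z\times1+1\times u$, where $z$ generates $H^2(S^2;\Zz)$. Since $L$ is
finite dimensional, there is a largest $n$ with $u^n\neq0$. But then
\[ 0=F^*(u^{n+1})=(n+1)\,z\times u^n, \]
which contradicts the K\"unneth formula.
\end{proof}

When $A$ is not integrable, there are arbitrarily short non-zero geodesics
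which are homotopic to zero. The key point of this paper is that they cannot
be contracted simultaneously over all of $M$.

\begin{proposition}\label{prop:key}
Let $U$ be as in Lemma \ref{lem:short}, and let $\sigma$ be a section of $A$
with values in $U$. Suppose that $a_1$ is a $\Gamma_c(A)$-path with
$a_1^x=a_{\sigma(x)}$ for every $x\in M$. If $a_1$ is homotopic to zero, then
$\sigma=0$.
\end{proposition}

\begin{proof}
Take a homotopy $a\,dt+b\,d\eps$ from $0$ to $a_1$, and let
$F:I^2\times M\to M$ be as in Lemma \ref{lem:eval}. By that lemma, each
$a_{\sigma(x)}$ is homotopic to zero. By Lemma \ref{lem:short}, it is constant
and $\sigma(x)\in\NN_x$.

We claim that $F(\eps,t,x)=x$ for all $(\eps,t)\in\partial I^2$ and all $x$.
This is clear for $t=0$ and for $\eps=0$. For $t=1$ it follows from
$\partial_\eps F=\#b\circ F=0$. For $\eps=1$ it holds because $a_{\sigma(x)}$
is constant.

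Let $L$ be a leaf. Since $F$ is made of flows of vector fields tangent to $L$,
it restricts to a smooth map $I^2\times L\to L$, for the manifold structure of
$L$. By the claim, this descends to a map $S^2\times L\to L$ as in Lemma
\ref{lem:Gottlieb}. Therefore, for $x\in L$, the element
\[ \exp\sigma(x)=\partial[F(\cdot,\cdot,x)] \]
has finite order. Since $\NN_x$ is torsion free, \eqref{eq:inj} gives
$\sigma(x)=0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Lie group $G(\gg)$}\label{group}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we prove Theorem \ref{thm:Lie3}. The charts of $G(\gg)$ come
from the bisections of a local Lie groupoid.

\subsection{Small bisections}
Every Lie algebroid $A$ integrates to a \textbf{local Lie groupoid}
\cite[Corollary 5.1]{CF03}, \cite{CMS1}. This means that the structure maps
are defined, and the groupoid axioms hold, near the units. We write $\s,\t$
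for the source and target, and $\al^R$ for the right-invariant vector field of
$\al\in\Gamma(A)$. These fields span $\Ker d\s$ and satisfy
$[\al^R,\be^R]=[\al,\be]^R$ and $d\t(\al^R)=\#\al$.

The exponential map of $\nabla$ sends a small $v\in A_x$ to $g(1)$, where $g$
is the path in $\s^{-1}(x)$ which starts at $1_x$ and has right logarithmic
derivative $a_v$. It is a diffeomorphism near the zero section, and we use it
to identify the local groupoid with a tube $U$ as in Lemma \ref{lem:short}.
Then $\s=p$ and the units form the zero section. Since
$a_{\lambda v}(t)=\lambda a_v(\lambda t)$, the ray $t\mapsto tv$ has right
logarithmic derivative $a_v$.

Let $W\subset\Gamma_c(A)$ be a convex $C^1$-open neighborhood of $0$ such that
every $\sigma\in W$ takes values in $U$ and $\phi_\sigma=\t\circ\sigma$ is a
diffeomorphism of $M$. The formulas
\[
(\sigma\tau)(x)=\sigma(\phi_\tau(x))\,\tau(x),\qquad
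\sigma^{-1}(x)=\sigma(\phi_\sigma^{-1}(x))^{-1}
\]
make sense, and satisfy the group axioms with unit $0$, on a
$C^1$-neighborhood of $0$ (compare \cite{NR}). They are built from composition
with fixed smooth maps, and from composition with and inversion of
diffeomorphisms. Hence they are $C^1$-continuous. They preserve the property
of being supported in a given compact set, and they take smooth families to
smooth families, so they are also smooth.

A smooth family $\sigma$ in $W$ has a \textbf{logarithmic derivative}
$\delta\sigma$. It is the $\Gamma_c(A)$-valued 1-form on the parameter space
defined by $d\sigma=(\delta\sigma)^R\circ\sigma$. If
$\delta\sigma=a\,dt+b\,d\eps$, equality of the mixed partial derivatives of
$\sigma$ gives \eqref{eq:flat}, so $\delta\sigma$ is flat. By right
invariance,
\begin{equation}\label{eq:right}
\delta(\sigma_t\tau)=\delta\sigma_t
\end{equation}
for a $C^1$-small path $\sigma_t$ and a fixed $C^1$-small $\tau$. For the
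straight path $t\mapsto t\sigma$, our choice of coordinates gives
\begin{equation}\label{eq:ray}
\delta(t\sigma)^x=a_{\sigma(x)},\qquad x\in M.
\end{equation}

\begin{definition}
A closed Lie subalgebra $\gg\subset\Gamma_c(A)$ is \textbf{admissible} if, for
some choice of $U$ and $W$, there is a subset $B\subset W$ containing $0$ such
that:
\begin{enumerate}
\item[(A1)] a smooth path $\sigma_t$ in $W$ which meets $B$ is contained in $B$
if and only if $\delta\sigma_t$ takes values in $\gg$;
\item[(A2)] there is a bijection $\kappa$ between two $C^1$-open neighborhoods
of $0$ in $\Gamma_c(A)$, with $\kappa(0)=0$ and with $\kappa^{\pm1}$ smooth
and $C^1$-continuous, such that $\sigma\in B$ if and only if
$\kappa(\sigma)\in\gg$.
\end{enumerate}
\end{definition}

\subsection{From the local group to the global group}

\begin{theorem}\label{thm:admissible}
If $\gg$ is admissible, then $G(\gg)$ is a simply connected regular Lie group
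with Lie algebra $\gg$.
\end{theorem}

\begin{proof}
Near $0$ we regard $B$ as a manifold modeled on $\gg$, with chart $\kappa$.
The proof has six steps.
\vskip 5pt

\emph{Step 1. Near $0$, the set $B$ is closed under products and inverses.}

Let $\sigma,\tau\in B$ be $C^1$-small. The small path
$\sigma_t=\kappa^{-1}(t\kappa(\sigma))$ joins $0$ to $\sigma$ in $B$, so
$\delta\sigma_t$ takes values in $\gg$. By \eqref{eq:right}, the paths
$\sigma_t\tau$ and $\sigma_t\sigma^{-1}$ have the same logarithmic derivative
as $\sigma_t$. The first starts at $\tau$ and the second ends at $0$. By (A1),
both lie in $B$, so $\sigma\tau\in B$ and $\sigma^{-1}\in B$.
\vskip 5pt

\emph{Step 2. There is a local homomorphism $\iota$ from $B$ to $G(\gg)$.}

Let $B_0$ be a $C^1$-open neighborhood of $0$ in $B$ with $\kappa(B_0)$
convex. For $\sigma\in B_0$ put $\iota(\sigma)=[\delta\sigma_t]$, where
$\sigma_t$ is a smooth path in $B_0$ from $0$ to $\sigma$. Two such paths are
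smoothly homotopic in $B_0$ with fixed end points, and the logarithmic
derivative of the homotopy is a homotopy of $\gg$-paths. So $\iota$ is well
defined. If $\sigma$ and $\tau$ are small, we can reach $\sigma\tau$ by
following $\tau_t$ and then $\sigma_t\tau$. By \eqref{eq:right},
$\iota(\sigma\tau)=\iota(\sigma)\iota(\tau)$.
\vskip 5pt

\emph{Step 3. The map $\iota$ is injective near $0$.}

Suppose that $\iota(\sigma)=1$. Since $W$ is convex, $\delta\sigma_t$ and
$\delta(t\sigma)$ are homotopic as $\Gamma_c(A)$-paths. Hence
$\delta(t\sigma)$ is homotopic to zero. By \eqref{eq:ray} and Proposition
\ref{prop:key}, $\sigma=0$. Applying this to $\sigma\tau^{-1}$, we see that
$\iota(\sigma)=\iota(\tau)$ implies $\sigma=\tau$ for small $\sigma,\tau$.

We now fix a $C^1$-open neighborhood $V=V^{-1}$ of $0$ in $B$. We take it so
small that all products of up to six of its elements are defined and lie in a
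neighborhood where the group axioms, \eqref{eq:right} and Steps 1--3 apply.
\vskip 5pt

\emph{Step 4. The set $\iota(V)$ generates $G(\gg)$.}

Let $a_\lambda(t)$ be a smooth family in $\gg$, with $(\lambda,t)$ in a
compact rectangle. Let $\sigma_\lambda^{t,t'}(x)$ be the image of $1_x$ under
the flow of $a_\lambda^R$ from time $t'$ to time $t$. For $x$ outside a fixed
compact set this is just $1_x$. By compactness, there is $\eta>0$ such that
for $|t-t'|<\eta$ the sections $\sigma_\lambda^{t,t'}$ are defined, form a
smooth family, and are as $C^1$-small as we wish. Their logarithmic derivative
in $t$ is $a_\lambda$, so by (A1) we can arrange that they lie in $V$. For a
subdivision $0,t_1,\dots,t_k,t$ with steps less than $\eta$, we obtain
\begin{equation}\label{eq:evol}
\bigl[a_\lambda|_{[0,t]}\bigr]=
\iota(\sigma_\lambda^{t,t_k})\cdots
\iota(\sigma_\lambda^{t_2,t_1})\,\iota(\sigma_\lambda^{t_1,0}).
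\end{equation}
Here $a_\lambda|_{[0,t]}$ is the pull-back of $a_\lambda\,dt$ by the linear
map $I\to[0,t]$. Taking $t=1$ proves the assertion.
\vskip 5pt

\emph{Step 5. $G(\gg)$ is a Lie group.}

For $g\in G(\gg)$ we use the parametrization
$V\ni\sigma\mapsto\iota(\sigma)g$. If those of $g$ and $h$ overlap, then
$gh^{-1}=\iota(\tau)$ for some $\tau\in V^2$. By Step 3, the transition map is
$\sigma\mapsto\sigma\tau$, defined on the open set
$\{\sigma\in V:\sigma\tau\in V\}$. We thus have a smooth atlas in which right
translations are smooth.

Conjugation by $\iota(\tau)$, with $\tau\in V$, is given near $1$ by the
smooth map $\sigma\mapsto\tau\sigma\tau^{-1}$. By Step 4, every conjugation is
smooth near $1$. Multiplication and inversion are then smooth everywhere,
because
\[
\iota(\sigma)g\,\iota(\tau)h=
\iota(\sigma)\bigl(g\,\iota(\tau)g^{-1}\bigr)gh,
\qquad
(\iota(\sigma)g)^{-1}=\bigl(g^{-1}\iota(\sigma^{-1})g\bigr)g^{-1}.
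\]

Next we check that smooth functions separate points, so that in particular
$G(\gg)$ is Hausdorff. Given $g\ne1$, choose a symmetric $C^1$-open
neighborhood $V_1$ of $0$ in $B$ with $V_1^2\subset V$ and
$g\notin\iota(V_1)$. If $h$ is in the closure of $\iota(V_1)$, then
$\iota(V_1)h$ meets $\iota(V_1)$, so $h\in\iota(V)$. The space $\gg$ is
nuclear, hence $\kappa(V_1)$ contains the unit ball of a continuous Hilbert
seminorm. A cut-off of the square of this seminorm is a smooth function on $V$
which equals $1$ at $0$ and vanishes outside $V_1$. Its extension by zero to
$G(\gg)$ is smooth and separates $1$ from $g$.
\vskip 5pt

\emph{Step 6. The Lie algebra, regularity, and simple connectedness.}

The tangent space $T_0B\subset\Gamma_c(A)$ is contained in $\gg$ by (A1), and
it contains $\gg$ by Step 4 applied to constant paths. The right-invariant
vector field with value $\al$ at $0$ is $\sigma\mapsto\al^R\circ\sigma$. Each
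evaluation map $\sigma\mapsto\sigma(x)$ relates it to $\al^R$. Since
$[\al^R,\be^R]=[\al,\be]^R$, the Lie algebra of $G(\gg)$ is $\gg$ with its
given bracket.

By \eqref{eq:evol}, the curve $g_\lambda(t)=[a_\lambda|_{[0,t]}]$ is smooth in
$(\lambda,t)$ and has right logarithmic derivative $a_\lambda$. So $G(\gg)$ is
regular and connected.

Finally, the charts are locally convex, so every loop at $1$ is homotopic to a
smooth loop $g$. If $a$ is its right logarithmic derivative, then
$g(t)=[a|_{[0,t]}]$, and hence $[a]=1$. Let $a_\eps$ be the paths in a
homotopy from $0$ to $a$. Then $[a_\eps]=1$ for all $\eps$, and the loops
$t\mapsto[a_\eps|_{[0,t]}]$ contract $g$.
\end{proof}

\subsection{Lagrangian and Legendrian bisections}
It remains to find the sets $B$. For a Jacobi bracket on $E$, the jet bundle
$J^1E$ is a Lie algebroid with $[j^1u,j^1v]=j^1\{u,v\}$. Its classical Spencer
operator $\mathcal D:\Gamma(J^1E)\to\Omega^1(M;E)$ is given by
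$\mathcal D(fj^1u)=df\otimes u$, and its kernel is $j^1\Gamma(E)$.

Suppose that a local Lie groupoid acts linearly on a vector bundle $E$. A form
$\theta$ with values in $\s^*E$ is \textbf{multiplicative} if
\begin{equation}\label{eq:mult}
(m^*\theta)_{(g,h)}=h^{-1}\cdot\mathrm{pr}_1^*\theta+\mathrm{pr}_2^*\theta
\end{equation}
near the units, where $m$ is the multiplication. Such a form pulls back to
zero on $M$. Its Spencer operator sends a section $\al$ to the pull-back of
$\Lie_{\al^R}\theta$ to $M$. We use the existence of local symplectic and
contact groupoids, in the form proved by Cabrera, M\u{a}rcu\c{t} and Salazar
\cite{CMS2}:
\begin{itemize}
\item For a Jacobi bracket on $E$, the algebroid $J^1E$ has a local
integration which acts on $E$ and carries a multiplicative $E$-valued 1-form
$\theta$. The kernel of $\theta$ is a contact structure, and its Spencer
operator is the classical one.
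\item For a Poisson manifold, $T^*M$ has a local integration which carries a
multiplicative real-valued symplectic form $\theta$, with Spencer operator
$\mathcal D=-d$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:Lie3}]
By Theorem \ref{thm:admissible}, it suffices to check admissibility. In case
(i) we take $B=W$ and $\kappa=\mathrm{id}$.

In cases (ii) and (iii) let $A=J^1E$ and $A=T^*M$ respectively, and let
$\gg=\Ker\mathcal D\cap\Gamma_c(A)$. This is the Lie algebra to be integrated;
in case (ii) the isomorphism is $j^1$. Take $U$ so small that $\theta$ is
defined on $U$ and \eqref{eq:mult} holds for $h\in U$ and $g$ near
$1_{\t(h)}$. Put
\[ B=\{\sigma\in W:\sigma^*\theta=0\}. \]
The flow of $\al^R$ is left translation by local bisections. Differentiating
\eqref{eq:mult} along it gives
$(\Lie_{\al^R}\theta)_h=h^{-1}\cdot\t^*\mathcal D\al$. Hence, for a path in
$W$ with $\delta\sigma_t=a(t)\,dt$,
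\[
\frac{d}{dt}(\sigma_t^*\theta)_x=
\sigma_t(x)^{-1}\cdot\bigl(\phi_{\sigma_t}^*\mathcal Da(t)\bigr)_x .
\]
As $\phi_{\sigma_t}$ is a diffeomorphism, $\sigma_t^*\theta$ is constant if
and only if $\mathcal Da(t)=0$ for all $t$. This proves (A1).

The unit section is Legendrian in case (ii) and Lagrangian in case (iii). By
the Legendrian and Lagrangian neighborhood theorems \cite{Loo,Wei}, there is a
diffeomorphism $\psi$ between neighborhoods of the zero section of $A$, equal
to the identity on $M$, with the following property. In case (ii) it takes
$\Ker\theta$ to the canonical contact structure of $J^1E$. In case (iii) it
takes $\theta$ to the canonical symplectic form of $T^*M$. For $C^1$-small
$\sigma$, the submanifold $\psi(\sigma(M))$ is the graph of the section
\[ \kappa(\sigma)=\psi\circ\sigma\circ(p\circ\psi\circ\sigma)^{-1}. \]
This map is smooth and $C^1$-continuous for the same reasons as the group
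operations. So is its inverse, which is given by the same formula with
$\psi^{-1}$. A section of $J^1E$ has Legendrian graph exactly when it is the
first jet of a section of $E$, and a 1-form has Lagrangian graph exactly when
it is closed. This proves (A2).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The group $G(M)$ and the smoothness of $\Sigma(M)$}\label{smoothness}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $M$ be a Poisson manifold, and let $G(M)=G(C_c^\infty(M))$ be the Lie
group given by Theorem \ref{thm:Lie3} (ii) for the trivial line bundle. Its
elements are the homotopy classes $[H]$ of time-dependent Hamiltonians $H_t$.
From now on $A=T^*M$.

The map $d:C_c^\infty(M)\to\Gamma_c(T^*M)$ preserves brackets. By Lemma
\ref{lem:eval}, the time-one flow of $H$ depends only on $[H]$, and so do the
classes of the cotangent paths $(dH)^x$. Thus $G(M)$ acts on $M$, and we have
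a morphism of groupoids
\[ \ev:G(M)\ltimes M\to\Sigma(M),\qquad ([H],x)\mapsto[(dH)^x]. \]
The subgroups in Theorem \ref{thm:main} are
\[ K_x=\{[H]: d_xH_t=0\text{ for all }t\}. \]
The next proposition completes the proof of parts (a) and (b).

\begin{proposition}\label{prop:ev}
The action of $G(M)$ on $M$ is smooth. The morphism $\ev$ is continuous and
surjective, and $\ev(g,x)=1_x$ if and only if $g\in K_x$. Hence $\ev$ induces
bijections $G(M)/K_x\to\s^{-1}(x)$.
\end{proposition}

\begin{proof}
A smooth curve in $G(M)$ is locally of the form $\iota(\sigma_\lambda)g$. By
the definition of $\iota$, it is then represented by a smooth family of
time-dependent Hamiltonians. The flows and the cotangent paths of such a
family depend smoothly on $\lambda$ and $x$. So the action is smooth, and
$\ev$ is continuous along smooth curves, hence continuous.

Choose a locally finite partition of unity $\chi_i$ with compact supports in
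coordinate charts. Choose $x_i^1,\dots,x_i^n\in C_c^\infty(M)$ which are
coordinates near the support of $\chi_i$. For $\xi\in T^*_xM$, with components
$\xi^i_k$ in the $i$-th chart, put
\[ \ell(\xi)=\sum_{i,k}\chi_i(x)\,\xi^i_k\,x_i^k\in C_c^\infty(M). \]
The map $\ell:T^*M\to C_c^\infty(M)$ is smooth and linear on the fibers, and
$d_x\ell(\xi)=\xi$. If $a$ is a smooth cotangent path starting over $x$, its
base path is an integral curve of the Hamiltonian $\ell(a(t))$. Therefore
\begin{equation}\label{eq:lift}
\ev([\ell\circ a],x)=[a],
\end{equation}
and $\ev$ is surjective.

If $g\in K_x$, then clearly $\ev(g,x)=1_x$. Conversely, let
$a\,dt+b\,d\eps$ be a cotangent homotopy from the zero path at $x$ to
$(dH)^x$, with base map $\gamma$. The family of functions
\[
P(\eps,t)=\ell(a(\eps,t))+
\eps\bigl(H_t-\ell(d_{\gamma(\eps,t)}H_t)\bigr)
\]
satisfies $P(0,t)=0$, $P(1,t)=H_t$ and
$d_{\gamma(\eps,t)}P(\eps,t)=a(\eps,t)$. Integrating along the Hamiltonian
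flow of $P(\eps,\cdot)$, we find a smooth family $Q(\eps,t)$ in
$C_c^\infty(M)$ with
\[ \partial_tQ+\{P,Q\}=\partial_\eps P,\qquad Q(\eps,0)=0. \]
So $P\,dt+Q\,d\eps$ is flat, and \eqref{eq:square} gives $[H]=[Q(\cdot,1)]$.
By Lemma \ref{lem:eval}, $a\,dt+d_\gamma Q\,d\eps$ is a morphism
$TI^2\to T^*M$. Its second component vanishes at $t=0$, so it equals $b$.
Hence $d_xQ(\eps,1)=b(\eps,1)=0$ for all $\eps$, and $[H]\in K_x$.
\end{proof}

For part (c) we use the exponential map
\[ q:U\to\Sigma(M),\qquad q(v)=[a_v], \]
on a tube $U\subset T^*M$. By Lemma \ref{lem:short},
\begin{equation}\label{eq:units}
q(v)\text{ is a unit}\iff v\in\NN.
\end{equation}
The homotopy classes of cotangent paths are the leaves of a foliation of
finite codimension on a Banach manifold. For $U$ small, $v\mapsto a_v$ is
transverse to this foliation (\cite[Section 4]{CF03},
\cite[Section 5]{CF04}). The saturation of an open subset of a transversal is
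open, so we may assume that $q$ is an open map. The following use of this fact
adapts the argument for \cite[Corollary 5.9]{CF03}.

\begin{proposition}\label{prop:dense}
If $D\subset M$ is dense, then every $v\in\NN\cap U$ lies in the closure of
$\bigcup_{y\in D}\NN_y$.
\end{proposition}

\begin{proof}
Let $O\subset U$ be an open neighborhood of $v\in\NN_x$. Then $q(O)$ is open
and contains $1_x$. The unit section is continuous, so $q(O)$ contains $1_y$
for some $y\in D$. By \eqref{eq:units}, $O$ meets $\NN_y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (c)]
The set $M_\reg$ is a union of leaves, and its components are regular Poisson
manifolds. By \cite[Section 6]{CF04}, for $y\in M_\reg$ the group $\NN_y$
consists exactly of the variations of area $A'_\omega(\gamma)$. So $r(y)$ is
the infimum of the norms of the non-zero elements of $\NN_y$. By Theorem
\ref{thm:CF}, (i) implies (ii), and it implies (iv) for every $D$.
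\vskip 5pt

\emph{(iv) implies (i).} Given $x\in M$, choose an open neighborhood $O$ of
$x$ and $c>0$ such that $r\geq c$ on $D\cap O$ and the open set
\[ O'=\{v\in T^*O:0<|v|<c\} \]
lies in $U$. Then $O'$ meets no $\NN_y$ with $y\in D$. By Proposition
\ref{prop:dense}, it does not meet $\NN$ at all. So the monodromy groups are
locally uniformly discrete, and Theorem \ref{thm:CF} applies.
\vskip 5pt

\emph{(ii) implies (iii).} Let $O$ be a Hausdorff open neighborhood of a unit.
On the open set $O'=\{g\in O:1_{\s(g)}\in O\}$, the units are the points where
the continuous maps $g\mapsto g$ and $g\mapsto1_{\s(g)}$ agree. Both take
values in $O$, so the units form a closed subset of $O'$. Thus the unit
section is locally closed in $\Sigma(M)$. By Proposition \ref{prop:ev}, $K$ is
its preimage under a continuous map, so $K$ is locally closed.
\vskip 5pt

\emph{(iii) implies (i).} Since $G(M)$ is regular, the map
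\[ e:U\to G(M)\times M,\qquad e(v)=([\ell\circ a_v],p(v)), \]
is smooth. By \eqref{eq:lift}, $\ev\circ e=q$, and by \eqref{eq:units},
$e^{-1}(K)=\NN\cap U$. Hence each $0_x$ has a neighborhood in which $\NN$ is
closed.

If $M$ were not integrable, Theorem \ref{thm:CF} would give non-zero elements
$v_n\in\NN$ converging to some $0_x$. After passing to a subsequence,
$v_n/|v_n|$ converges to a unit vector $w\in T_x^*M$. For fixed $\lambda>0$,
the integer multiples $\lfloor\lambda/|v_n|\rfloor\,v_n$ belong to $\NN$ and
converge to $\lambda w$. So $\lambda w\in\NN_x$ for all small $\lambda>0$.
This is impossible, because $\NN_x$ is countable.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Examples}\label{examples}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{The algebroid of a closed 2-form}
A closed 2-form $\omega$ on a connected manifold $M$ defines a Lie algebroid
$A_\omega=TM\oplus\Rr$. It is integrable exactly when the group of spherical
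periods of $\omega$ is discrete \cite{CF03}. Take $M=S^2\times S^2$, with
factors of areas $1$ and $\sqrt2$. Then $A_\omega$ is not integrable, while
$\Gamma(A_\omega)$ is the Lie algebra of a regular Fr\'echet Lie group. This
answers the question of \cite{SW1} in the negative. Thus a local groupoid need
not be globalizable even when its small bisections embed in a Lie group. (The
converse statement in \cite[Section 5]{NR} concerns the local group of
\emph{all} bisections.)

\subsection{The group alone does not detect integrability}
Let $\Pi_0$ be the Poisson tensor of the unit sphere, and let $c$ be a
positive function on $S^1$. Write $M_c$ for $S^2\times S^1$ with the Poisson
tensor $\Pi_0/c$. Multiplication by $c$ is an isomorphism from the Poisson Lie
algebra of $M_1$ to that of $M_c$, so all the groups $G(M_c)$ are isomorphic.
The leaves have area $4\pi c$, hence $r=4\pi|c'|$ wherever $c'\ne0$. It
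follows that $M_c$ is integrable only when $c$ is constant. So the subgroups
$K_x$ are an essential part of criterion (iii).

\subsection{Limits at singular points}
Condition (iv) uses no monodromy at singular points, but the lower limit must
still be taken at those points. On $S^2\times\Rr^3$, with coordinates
$(x,y,z)$ on $\Rr^3$, consider
\[
\Pi=\frac{1}{1+z^2}\,\Pi_0+
z\,\frac{\partial}{\partial x}\wedge\frac{\partial}{\partial y}.
\]
The regular part is $\{z\neq0\}$, and there $r=8\pi|z|$. So $M_\reg$ is
integrable and $M$ is not.

\subsection{The hypotheses of Theorem \ref{thm:Lie3}}\label{ex:sharp}
If $\gg$ is the Lie algebra of a regular Lie group, the adjoint representation
shows that each $\ad_f$ generates a smooth one-parameter group $T_t$ of
bounded linear maps of $\gg$. We use this to show that two hypotheses cannot
be removed.

First, let $\gg=C^\infty(\Rr^2)$ with the standard Poisson bracket, and let
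$f=x^2y$. If $\gamma$ is an integral curve of $\{f,\cdot\}$ and $h\in\gg$,
then $(T_{t-s}h)(\gamma(s))$ is independent of $s$. Hence
$h(\gamma(t))=(T_th)(\gamma(0))$, which is bounded on bounded time intervals.
Taking $h=x$ gives a contradiction, since solutions of $\dot x=\pm x^2$ blow
up in finite time. So the restriction on supports is needed.

Second, local Lie algebras on bundles of rank two need not integrate. The
complexified vector fields on $S^1$ are a well-known example (see Lempert
\cite{Lem}). For $f=i\partial_\theta$, the map $T_1$ would multiply
$e^{in\theta}\partial_\theta$ by $e^{-n}$ for every $n\in\Zz$, and no bounded
linear map does this.

\begin{remark}
The group of Hamiltonian diffeomorphisms of $M$ is a quotient of $G(M)$. We
have not shown that this quotient is itself a Lie group, and our charts do not
descend to it in any obvious way. Results on Lie groups of Poisson
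diffeomorphisms, for special classes of Poisson manifolds, can be found in
\cite{Smi}.
\end{remark}

\end{document}
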